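# Two arc-disjoint paths in planar digraphs is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-complete to decide whether a planar digraph contains an $s$–$t$ path and a $t$–$s$ path with no common arc. This holds even if $s$ and $t$ lie on the outer face and the digraph is an orientation of a subgraph of a grid. Hence the arc-disjoint paths problem in planar digraphs is NP-complete for every fixed number $k\ge2$ of paths. Its complexity was previously unknown for every such $k$.

## 1. Introduction

In the *$k$ arc-disjoint paths problem* we are given a digraph and pairs $(s_1,t_1),\dots,(s_k,t_k)$, and we ask for pairwise arc-disjoint $s_i$–$t_i$ paths. The case of the two pairs $(s,t)$ and $(t,s)$ is the *round-trip problem*. It asks whether some closed directed trail contains both $s$ and $t$.

### Previous results

Fortune, Hopcroft and Wyllie [5] proved that the problem is NP-complete in general digraphs for $k=2$, and polynomial in acyclic digraphs for fixed $k$. In planar digraphs the *vertex*-disjoint version is polynomial for fixed $k$ (Schrijver [12]), and even fixed-parameter tractable (Cygan, Marx, Pilipczuk and Pilipczuk [2]).

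The *arc*-disjoint version in planar digraphs is a long-standing open problem, even for $k=2$; see Schrijver [13], Naves and Sebő [11], and [2]. The best lower bounds I know of are the following.

- Vygen [15] proved NP-completeness in planar acyclic digraphs when $k$ is part of the input.
- Müller [9] proved NP-completeness in planar digraphs with two terminal pairs, each requesting an unbounded number of paths.
- Naves [10] proved the same for the pairs $(s,t)$ and $(t,s)$ on one face, again with an unbounded number of paths.
- Chitnis [1] proved W[1]-hardness in $k$ for planar acyclic digraphs. He also excluded time $f(k)n^{o(k)}$ under the Exponential Time Hypothesis (ETH).

All of these are consistent with a polynomial algorithm for every fixed $k$.

### New results

**Theorem 1.** The round-trip problem is NP-complete in planar digraphs. This remains true when all of the following hold:

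- $s$ and $t$ lie on the outer face;
- all in-degrees and out-degrees are at most 2;
- the digraph is an orientation of a subgraph of a square grid.

**Corollary 2.**

1. For every fixed $k\ge 2$, the $k$ arc-disjoint paths problem is NP-complete in planar digraphs.
2. Let $k=2$, with four distinct terminals on the outer face. The problem is NP-complete for the cyclic orders $s_1,t_1,s_2,t_2$ and $s_1,s_2,t_1,t_2$. It is polynomial for the remaining order $s_1,s_2,t_2,t_1$.
3. For $k=2$, the problem can be solved in time $2^{O(\sqrt n)}$ in $n$-vertex planar digraphs. Under ETH it cannot be solved in time $2^{o(\sqrt n)}$.

The two algorithmic statements are routine. They are included to show that the hardness results are tight.

### Method

A related construction is the select-and-validate reduction of Fluschnik, Hatzel, Härtlein, Molter and Seidler [3] for Minimum Shared Edges on subgraphs of grids, which builds on [4]. There, many paths select rows of a grid and saturate capacity-limiting gadgets. A validation path must then cross every column through a stretch that the selection has left available.

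Our scheme is loosely analogous. A truth value is selected by occupying a short *channel* or leaving it free, and a clause is validated by a detour through a free channel.

In [3] the selection is enforced by counting an unbounded number of paths, whereas we have only two. We therefore run *both ends of both paths* side by side, as a bundle of four strands. As in [5], the routing is forced by induction from the ends of the paths. The new point is that four strands suffice to build a switch in the plane: each half of the bundle prevents the other half from escaping into a channel. Later parts of the same bundle do the validation.

Mixing vertices where paths may cross with vertices where they may not is a device also used in [1, 10].

## 2. Preliminaries

Paths are directed and simple.

### 2.1 The source problem

A *two-sided formula* is a CNF formula with a crossing-free drawing of the following kind. The variables are disjoint intervals of a horizontal line. Each clause lies above or below the line. It has three *legs*, one for each literal, which stay on that side and end at the intervals of the corresponding variables. A literal may be repeated, so shorter clauses can be padded by doubling a leg.

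We use one hardness result.

**Fact** (Lichtenstein [8]; see Knuth and Raghunathan [7] for the layout). A 3-CNF formula of size $N$ can be transformed in polynomial time into an equisatisfiable two-sided formula of size $O(N^2)$.

We may assume that the legs meet the line at distinct points, and we order them from left to right. Planarity gives the following nesting property.

**(N)** If a clause has a leg between two consecutive legs of another clause on the same side, then all its legs lie between those two.

### 2.2 Narrow vertices

Some vertices will be declared *narrow*. Each has two in-arcs and two out-arcs, and its in-arcs are consecutive in the cyclic order around it.

A *round trip* is a pair of arc-disjoint paths, $P$ from $s$ to $t$ and $Q$ from $t$ to $s$, that share no narrow vertex.

At the end of the construction we split each narrow vertex $v$ into an arc $v^-\to v^+$. The vertex $v^-$ receives the in-arcs of $v$, and $v^+$ receives its out-arcs. This preserves planarity and turns the condition on narrow vertices into ordinary arc-disjointness.

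### 2.3 Words and interfaces

We draw the digraph from left to right. The arcs meeting a vertical line, listed from top to bottom, form a *word*. Unbarred letters denote arcs directed to the right, and barred letters denote arcs directed to the left.

A rule $U\Rightarrow V$ creates one vertex. The consecutive arcs $U$ of the current word attach to it from the left, and new arcs $V$ attach to it from the right. Names may be reused for the new arcs. Any sequence of such rules gives a plane drawing.

The digraph is a chain of constant-size *modules*. Consecutive modules are joined by an *interface* of six arcs, of one of two types:

$$
\text{type }+:\quad p_1\;p_0\;\bar q\;\bar p\;q_0\;q_1,
\qquad\qquad
\text{type }-:\quad \bar q_1\;\bar q_0\;p\;q\;\bar p_0\;\bar p_1 .
$$

The first two arcs are the *upper rails* and the last two are the *lower rails*. When discussing a module, we put primes on the arcs of its right interface.

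### 2.4 Routings and states

A *passage* of a module is a path that enters by a boundary arc, stays inside, and leaves by a boundary arc. An arc that runs through the module untouched is itself a passage.

A *routing* is a family of arc-disjoint passages, each coloured $P$ or $Q$, no two of which share a narrow vertex. The vertices $s$ and $t$ lie outside all modules, so a round trip induces a routing in every module.

An interface is *clean, with state $(a,b)\in\{0,1\}^2$*, if:

- the used arcs are exactly the two middle arcs, the upper rail with index $a$, and the lower rail with index $b$; and
- each used arc has the colour indicated by its letter.

For type $+$, this means that $P$ uses $p_a$ and $\bar p$, that $Q$ uses $q_b$ and $\bar q$, and that the other two arcs are unused. We identify 1 with true.

Suppose the left interface of a module is clean and of type $+$. We write $P^+$ and $Q^+$ for the passages that begin with $p_a$ and $q_b$. We write $P^-$ and $Q^-$ for those that end with $\bar p$ and $\bar q$. We do not assume that $P^+\ne P^-$, that $Q^+\ne Q^-$, or that there are no other passages.

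### 2.5 Two symmetries

- *Mirroring* exchanges top and bottom, and exchanges the colours and the letters $p,q$. It preserves the interface type and swaps $a$ with $b$.
- *Reversal* reverses all arcs, and exchanges the colours and the letters $p,q$. It swaps the two interface types and preserves the state.

Both map routings to routings and clean interfaces to clean interfaces. We therefore define and analyse modules only for a left interface of type $+$. At an interface of type $-$ we use the reversed module, which has the same effect on states.

## 3. The modules

### 3.1 Free

The module **Free** consists of the single vertex $p_1p_0\Rightarrow p_1p_0$.

If its left interface is clean with state $(a,b)$, then its right interface is clean with state $(a',b)$. Both values of $a'$ can be realised.

### 3.2 Two small grids

The *lock* has vertices $ij$ with $1\le i\le3$ and $1\le j\le2$. The *or-grid* has vertices $ij$ with $1\le i,j\le3$. In both, each internal arc increases one coordinate by one. Narrow vertices are shown in brackets.

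```
          lock                             or-grid

       q̄1'    q̄0'                     q̄1'    q̄0'
        ↓      ↓                       ↓      ↓
 p1 →  [11] →  12  → e0         p1 →   11  →  12  →  13
        ↓      ↓                       ↓      ↓      ↓
 p0 →   21  → [22] → e1         p0 →   21  → [22] →  23 → e0
        ↓      ↓                       ↓      ↓      ↓
        31  →  32                      31  →  32  →  33 → e1
               ↓                              ↓
               q̄                              q̄
```

In both grids, $p_1$ and $\bar q_1'$ enter at 11, $p_0$ enters at 21, $\bar q_0'$ enters at 12, and $\bar q$ leaves from 32. The arcs $e_0,e_1$ leave from 12, 22 in the lock, and from 23, 33 in the or-grid.

The clockwise order of the boundary arcs is $\bar q,p_0,p_1,\bar q_1',\bar q_0',e_0,e_1$. So either grid can be drawn with left word $p_1\,p_0\,\bar q$ and right word $\bar q_1'\,\bar q_0'\,e_0\,e_1$.

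Call $(a,a',c)$ *feasible* if the grid has a path from $p_a$ to $e_c$ and a path from $\bar q'_{a'}$ to $\bar q$ that share no arc and no narrow vertex.

**Lemma 3.**

1. In the lock, exactly $(1,0,0)$ and $(0,1,1)$ are feasible.
2. In the or-grid, $(0,0,0)$ is infeasible, while $(1,0,0)$, $(0,1,0)$ and $(0,0,1)$ are feasible.

*Proof.* (1) Let $a=1$. The first path occupies 11, so the second enters at 12 and follows column 2. It occupies 22, so the first path leaves by $e_0$. Row 1 and column 2 realise this triple.

Let $a=0$. The first path cannot reach row 1, so it leaves by $e_1$ and occupies 22. The second path must avoid 22, so it enters at 11. Row 2 and the path $11,21,31,32$ realise this triple.

(2) For $(0,0,0)$ the paths must be row 2 and column 2, which share the narrow vertex 22. The other three triples are realised as follows.

| $(a,a',c)$ | first path | second path |
|---|---|---|
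| $(1,0,0)$ | 11, 12, 13, 23 | 12, 22, 32 |
| $(0,1,0)$ | 21, 22, 23 | 11, 21, 31, 32 |
| $(0,0,1)$ | 21, 31, 32, 33 | 12, 22, 32 |

∎

### 3.3 Step and Clause

Attach one of the two grids to the upper arcs $p_1p_0\bar q$ of the interface. Attach a mirrored lock to the lower arcs $\bar p\,q_0q_1$, and write $f_0,f_1$ for its copies of $e_0,e_1$. The word is now

$$\bar q_1'\;\bar q_0'\;e_0\;e_1\;f_1\;f_0\;\bar p_0'\;\bar p_1' .$$

Add a narrow vertex $\nu$ by the rule $e_1f_1\Rightarrow e_1f_1$. Then add the vertices $e_0e_1\Rightarrow p'$ and $f_1f_0\Rightarrow q'$. The resulting word is an interface of type $-$.

This module is called **Step** if the upper grid is the lock, and **Clause** if it is the or-grid.

**Lemma 4.** Consider a routing of Step or Clause whose left interface is clean with state $(a,b)$. Then the right interface is clean, and its state $(a',b')$ satisfies

$$
\begin{array}{ll}
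\text{Step:}& a\vee b,\qquad a'=\neg a,\qquad b'=\neg b;\\
\text{Clause:}& a\vee a'\vee b,\qquad b'=\neg b .
\end{array}
$$

Conversely, every such transition of Step is realised by a routing. So is every such transition of Clause with $(a,a')\neq(1,1)$.

*Proof.* The passage $P^+$ cannot leave by $\bar q$, which has colour $Q$. So it leaves the upper grid by some $e_c$. The passage $Q^-$ cannot begin with $p_a$, which has colour $P$, or with the unused arc $p_{1-a}$. So it begins with some $\bar q'_{a'}$, and $(a,a',c)$ is feasible.

Symmetrically, $Q^+$ leaves the lower grid by some $f_d$, and $P^-$ begins with some $\bar p'_{b'}$. Lemma 3 gives $b'=d=\neg b$.

Now $P^+$ and $Q^+$ end with $p'$ and $q'$ in some order. If $P^+$ ended with $q'$ and $Q^+$ with $p'$, both would visit $\nu$. Hence $P^+$ ends with $p'$ and $Q^+$ with $q'$. The module has only four out-arcs, so there is no fifth passage. Thus the right interface is clean.

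Since $\nu$ is narrow, $c=1$ implies $d=0$, that is, $b=1$. In Step we have $a'=c=\neg a$, and hence $a\vee b$. In Clause we have $a\vee a'\vee c$, and hence $a\vee a'\vee b$.

For the converse, take the paths from Lemma 3. In Clause, choose $c=1$ exactly when $a=a'=0$. In every case at most one of $c,d$ equals 1, so the paths extend to $p'$ and $q'$. ∎

### 3.4 The port

The *port* $\Pi$ is built on two adjacent tracks $p_1\,\bar y_1$, one directed forward (rightward) and one backward. Let them cross four times, at ordinary vertices $w_1,w_2,w_3,w_4$ from left to right. Add two more vertices, each at a place where its track is the upper one.

- The *exit* is $\bar y_1\Rightarrow r\,\bar y_1$. It lies between $w_1$ and $w_2$.
- The *entry* is $p_1\Rightarrow\bar r\,p_1$. It lies either to the left of $w_1$, or between $w_2$ and $w_3$.

The new arcs $\bar r$ (entering $\Pi$) and $r$ (leaving $\Pi$) form the *channel*. The two positions of the entry give the right words

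$$\bar r\;r\;p_1\;\bar y_1\qquad\text{and}\qquad r\;\bar r\;p_1\;\bar y_1 .$$

So we may choose the vertical order of the channel arcs freely.

In both versions $\Pi$ contains a path from $\bar r$ to $r$. In the first it runs through entry, $w_1$, $w_2$, exit. In the second it runs through entry, $w_3$, $w_2$, exit.

**Lemma 5.** Suppose that a $P$-passage enters $\Pi$ by its left arc $p_1$, and a $Q$-passage leaves $\Pi$ by its left arc $\bar y_1$. Then the former follows the whole forward track, the latter follows the whole backward track, and both channel arcs are unused.

*Proof.* Go through the vertices of $\Pi$ from left to right, tracing the $P$-passage forward and the $Q$-passage backward.

At a crossing $w_i$, the left out-arc belongs to the $Q$-passage, so the $P$-passage leaves to the right. The left in-arc belongs to the $P$-passage, so the $Q$-passage arrives from the right.

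The entry has a single out-arc. The $P$-passage takes it, so $\bar r$ is unused. The exit has a single in-arc. The $Q$-passage takes it, so $r$ is unused. ∎

### 3.5 Write

The module **Write** is the planar switch. Start from the word $p_1p_0\bar q\,\bar p\,q_0q_1$ and apply the rules below in order. The vertices $\alpha,\beta,\gamma$ are narrow, and their rules show that each has consecutive in-arcs. The last two columns list the resulting adjacencies.

| vertex | rule | entered from | leads to |
|---|---|---|---|
| $v_1$ | $\bar q\Rightarrow\bar y_1\bar y_2$ | $\alpha,\ \beta$ | $\bar q$ |
| $v_2$ | $\bar p\Rightarrow\bar y_3\bar y_4$ | $\beta,\ \gamma$ | $\bar p$ |
| $\alpha$ | $p_0\bar y_1\Rightarrow\bar y_1p_0$ | $p_0,\ \Pi$ | $v_1,\ v_3$ |
| $\beta$ | $\bar y_2\bar y_3\Rightarrow\bar y_2\bar y_3$ | $v_3,\ v_9$ | $v_1,\ v_2$ |
| $\gamma$ | $\bar y_4q_0\Rightarrow q_0\bar y_4$ | $q_0,\ v_8$ | $v_2,\ v_8$ |
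| $\Pi$ | port on $p_1\bar y_1$ | $p_1,\ v_4,\ \bar r$ | $\alpha,\ v_6,\ r$ |
| $v_3$ | $p_0\bar y_2\Rightarrow\bar y_2p_0$ | $\alpha,\ v_4$ | $\beta,\ v_5$ |
| $v_4$ | $\bar y_1\bar y_2\Rightarrow\bar q$ | $v_5$ | $\Pi,\ v_3$ |
| $v_5$ | $\bar q\,p_0\Rightarrow p_0\bar q$ | $v_3,\ \bar q'$ | $v_4,\ v_6$ |
| $v_6$ | $p_1p_0\Rightarrow p$ | $\Pi,\ v_5$ | $v_7$ |
| $v_7$ | $p\Rightarrow p_1p_0$ | $v_6$ | $p_1',\ p_0'$ |
| $v_8$ | $q_0\bar y_4\Rightarrow\bar y_4q_0$ | $\gamma,\ v_9$ | $\gamma,\ q_0'$ |
| $v_9$ | $\bar y_3\bar y_4\Rightarrow\bar p$ | $\bar p'$ | $\beta,\ v_8$ |

The arc $q_1=q_1'$ runs through untouched. Every rule acts on consecutive arcs, as the intermediate words show (the channel is omitted):

$$
\begin{array}{ll}
\text{after }v_2: & p_1\;p_0\;\bar y_1\;\bar y_2\;\bar y_3\;\bar y_4\;q_0\;q_1\\
\text{after }\gamma\text{, and after }\Pi: & p_1\;\bar y_1\;p_0\;\bar y_2\;\bar y_3\;q_0\;\bar y_4\;q_1\\
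\text{after }v_4: & p_1\;\bar q\;p_0\;\bar y_3\;q_0\;\bar y_4\;q_1\\
\text{after }v_7: & p_1\;p_0\;\bar q\;\bar y_3\;q_0\;\bar y_4\;q_1\\
\text{after }v_9: & p_1\;p_0\;\bar q\;\bar p\;q_0\;q_1 .
\end{array}
$$

So Write is planar. Its right word is an interface of type $+$ with the two channel arcs directly above it.

**Lemma 6.** Consider a routing of Write whose left interface is clean with state $(a,b)$, where $a\ne b$. Then the right interface is clean with state $(a',b)$ for some $a'$. Moreover:

1. If $a=1$, both channel arcs are unused.
2. If $a=0$, the channel arcs are either both unused or are the two ends of one passage.

Conversely, both values of $a'$ can be realised. If $a=0$, this can be done with or without a channel passage, of either colour.

*Proof.* **State $(1,0)$.** We show that the passages are exactly

$$
\begin{array}{ll}
P^+:\ p_1,\Pi,v_6,v_7,p'_{a'} &\qquad Q^-:\ \bar q',v_5,v_4,\Pi,\alpha,v_1,\bar q\\
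Q^+:\ q_0,\gamma,v_8,q_0' &\qquad P^-:\ \bar p',v_9,\beta,v_2,\bar p .
\end{array}
$$

The passage $Q^+$ occupies $\gamma$. So $P^-$ reaches $v_2$ from $\beta$, and therefore $Q^-$ reaches $v_1$ from $\alpha$. Since $p_0$ is unused, $Q^-$ reaches $\alpha$ from $\Pi$.

Lemma 5 now applies. The channel is unused, $P^+$ continues through $v_6$ and $v_7$, and $Q^-$ comes to $\Pi$ through $v_5$ and $v_4$.

No other passage visits $\alpha$, which is narrow, or $v_4$, which has in-degree one. Hence both in-arcs of $v_3$ are unused. It follows that $Q^-$ reaches $v_5$ by $\bar q'$, and that $P^-$ reaches $\beta$ through $\bar p'$ and $v_9$.

Finally, $Q^+$ cannot go from $\gamma$ to $v_2$, whose only out-arc has colour $P$. So it goes to $v_8$. It cannot return to $\gamma$, so it leaves by $q_0'$.

Every in-arc of the module is now known to be unused or to begin one of these four passages. So there are no other passages.

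**State $(0,1)$.** We show that the routing contains

$$
\begin{array}{ll}
P^+:\ p_0,\alpha,v_3,v_5,v_6,v_7,p'_{a'} &\qquad Q^-:\ \bar q',v_5,v_4,v_3,\beta,v_1,\bar q\\
Q^+:\ q_1 &\qquad P^-:\ \bar p',v_9,v_8,\gamma,v_2,\bar p .
\end{array}
$$

The passage $P^+$ occupies $\alpha$. So $Q^-$ reaches $v_1$ from $\beta$, and therefore $P^-$ reaches $v_2$ from $\gamma$. Since $q_0$ is unused, $P^-$ reaches $\gamma$ from $v_8$. It does not visit $\gamma$ twice, so it reaches $v_8$ through $\bar p'$ and $v_9$. As $v_9$ has in-degree one, $Q^-$ reaches $\beta$ from $v_3$.

The passage $P^+$ cannot go from $\alpha$ to $v_1$, whose only out-arc has colour $Q$. So it uses $\alpha\to v_3$. Hence $Q^-$ reaches $v_3$ through $v_5$ and $v_4$.

The arcs $v_3\to\beta$ and $v_5\to v_4$ belong to $Q^-$, so $P^+$ continues through $v_5,v_6,v_7$. In particular it uses $v_3\to v_5$, so $Q^-$ reaches $v_5$ by $\bar q'$.

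Any further passage must begin with $\bar r$. It cannot leave $\Pi$ towards the occupied narrow vertex $\alpha$. Nor can it leave towards $v_6$, whose only out-arc is taken. So it ends with $r$.

**Converse.** Each of the two displayed families is a routing, for either value of $a'$. The second avoids $\Pi$, so the path from $\bar r$ to $r$ in $\Pi$ can be added to it. ∎

### 3.6 Read

The channel of a Write continues to the right, above the following modules, until a **Read** closes it. A Read always closes the channel directly above its left interface. This is the most recently created channel on that side that has not yet been closed.

Read acts on the subword $r\,\bar r\,p_1$. It has two vertices,

$$\bar r\,p_1\Rightarrow(\text{empty word})\qquad\text{and}\qquad r\Rightarrow p_1' .$$

Thus the rail $p_1$ leads into $\bar r$, and $r$ leads into $p_1'$. The other five interface arcs run through untouched.

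The reversed Read needs the channel arcs in the opposite vertical order. In either case we choose the version of the port, in the corresponding Write, that supplies the required order.

The next lemma is immediate from the definition.

**Lemma 7.** Consider a routing of Read whose left interface is clean with state $(a,b)$. Suppose the two channel arcs are both unused or are used with the same colour. Then the right interface is clean with state $(a,b)$, and the channel is used if and only if $a=1$. ∎

## 4. Proof of Theorem 1

Membership in NP is clear. Let $\varphi$ be a two-sided formula.

### 4.1 Construction

Let **Tie** be the sequence Free, Step, Step. Suppose Free produces the state $(a,b)$. The first Step requires $a\vee b$. It negates both bits, so the second Step requires $\neg a\vee\neg b$. Hence Tie transforms every state with second bit $b$ into exactly $(\neg b,b)$, and this transition can always be realised.

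**Start.** Create $s$ with right word $p\,\bar q$. Below it, create $t$ with right word $\bar p\,q$. Apply $p\Rightarrow p_1p_0$ and $q\Rightarrow q_0q_1$. This gives the first interface.

**Variables.** Process the variables from left to right. For a variable $x$, append a mirrored Free and then Tie. We regard the second bit chosen by the mirrored Free as the value of $x$. The state is then $(\neg x,x)$.

**Legs.** Next, process the legs at $x$ from left to right. Before and after each leg, the state will be $(\neg x,x)$ or $(x,\neg x)$. Which of these two expressions applies is determined by the construction, independently of the value of $x$. One Step exchanges them.

Consider a leg above the line with literal $\ell\in\{x,\neg x\}$. If necessary, append a Step so that the state is $(\neg\ell,\ell)$.

- If it is the first or second leg of its clause, append
$$\text{Write, Tie.}$$
The resulting state is $(\neg\ell,\ell)$.
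- If it is the third leg of its clause, append
$$\text{Free, Read, Clause, Read, Tie.}$$
The resulting state is $(\ell,\neg\ell)$.

For a leg below the line, use the mirror image of this procedure, starting from the state $(\ell,\neg\ell)$. Its channels run below the chain of modules.

**End.** At the last interface, merge each pair of rails into a single arc. Attach the four remaining arcs to one ordinary vertex $z$.

Consider the third leg of a clause. By (N), every other clause on the same side with a leg after this clause's first leg and before its third has already been completed. So the two most recent unclosed channels on that side belong to this clause. The first Read closes the channel of its second leg, and the second Read closes the channel of its first leg. In particular, every channel is eventually closed.

The result is a plane digraph $D_\varphi$ of size $O(|\varphi|)$, with $s$ and $t$ on the outer face. All its in-degrees and out-degrees are at most 2.

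### 4.2 A round trip gives a satisfying assignment

Let $(P,Q)$ be a round trip. Each of $s,t$ has exactly one in-arc and one out-arc. So the first interface is clean.

By induction from left to right, every interface is clean and the states are as described in the construction:

- For Free, Step and Clause, use Section 3.1 and Lemma 4.
- Each Write is entered in a state with $a\neq b$, so Lemma 6 applies.
- For a Read, Lemma 6 has already been applied to the corresponding Write. It supplies the hypothesis of Lemma 7.

In particular, each variable receives a single truth value, and this value is used at all its legs.

Consider a clause above the line, with literals $\ell_1,\ell_2,\ell_3$ from left to right. Clauses below the line are symmetric. For $i=1,2$, the Write of the $i$th leg is entered in state $(\neg\ell_i,\ell_i)$. By Lemma 6, its channel can be used only if $\ell_i$ is true.

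The Clause module has left state $(a,\ell_3)$ and right state $(a',\neg\ell_3)$, for some $a$ and $a'$. Lemma 4 gives $a\vee a'\vee\ell_3$. If $a=1$, the first Read uses its channel, so $\ell_2$ is true. If $a'=1$, the second Read uses its channel, so $\ell_1$ is true. In every case the clause is satisfied.

### 4.3 A satisfying assignment gives a round trip

Fix a satisfying assignment. Start in any state, and give each variable its assigned value at its mirrored Free. In each clause choose one true literal. At the corresponding Clause module (described for a clause above the line) set

$$
(a,a')=\begin{cases}(0,1)&\text{if }\ell_1\text{ is chosen},\\(1,0)&\text{if }\ell_2\text{ is chosen},\\(0,0)&\text{if }\ell_3\text{ is chosen.}\end{cases}
$$

The preceding Free can produce this value of $a$, and Lemma 4 realises the transition.

A Read needs its channel only when the corresponding literal is true. In that case Lemma 6 provides the channel passage, in the required colour. Each channel is attached to only one Read. All the remaining transitions are realised by Section 3.1 and Lemmas 4 and 6.

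In these routings, each used arc of an interface is joined to the arc of the same colour and direction in the next interface. In a Read this connection may run through the channel. So the $P$-passages concatenate to a walk from $s$ to $z$ and then to $t$. The $Q$-passages concatenate to a walk from $t$ to $z$ and then to $s$.

Together the two walks use each arc and each narrow vertex at most once. Deleting closed subwalks gives a round trip.

### 4.4 The grid

Split the narrow vertices as in Section 2.2, and subdivide arcs to remove parallel and antiparallel pairs. We obtain an equivalent instance of the ordinary round-trip problem. It has size $O(|\varphi|)$ and satisfies the first two restrictions of Theorem 1.

Every connected plane graph of maximum degree at most 4 has an orthogonal grid drawing of polynomial area with the same embedding and outer face, and such a drawing can be computed in polynomial time [14]. Take such a drawing and subdivide each arc at every grid point on it. Subdivision does not change the answer, and the result is an orientation of a subgraph of a grid. ∎

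## 5. Proof of Corollary 2

**Hardness in (1) and (2).** Add four new vertices in the outer face, with arcs

$$s_1\to s,\qquad s\to t_2,\qquad s_2\to t,\qquad t\to t_1 .$$

Arc-disjoint $s_1$–$t_1$ and $s_2$–$t_2$ paths correspond exactly to round trips. The two new vertices at $t$ can be drawn in either order, which gives the cyclic orders $s_1,t_1,s_2,t_2$ and $s_1,s_2,t_1,t_2$. For $k>2$, add $k-2$ isolated arcs, each joining a new terminal pair.

**The polynomial case of (2).** Use a maximum flow to look for two arc-disjoint paths from $\{s_1,s_2\}$ to $\{t_1,t_2\}$ with distinct starts and distinct ends. If there are none, the answer is no.

Otherwise the answer is yes. Indeed, suppose the paths join $s_1$ to $t_2$ and $s_2$ to $t_1$. In the order $s_1,s_2,t_2,t_1$ their ends alternate on the outer face, so the paths share a vertex. Exchange their tails there and delete closed subwalks.

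**(3).** Before the grid drawing, the reduction maps a 3-CNF formula of size $N$ to a digraph with $O(N^2)$ vertices. An algorithm with running time $2^{o(\sqrt n)}$ would therefore solve 3-SAT in time $2^{o(N)}$. By the Sparsification Lemma [6], this contradicts ETH.

For the upper bound, we may assume $s_i\ne t_i$. A solution exists exactly when there are disjoint arc sets $A_1,A_2$ such that, in each $A_i$:

- all in-degrees and out-degrees are at most one; and
- out-degree minus in-degree is $1$ at $s_i$, $-1$ at $t_i$, and $0$ elsewhere.

Dynamic programming over a tree decomposition checks this with 16 degree states per bag vertex. A planar graph has a tree decomposition of width $O(\sqrt n)$ that can be computed in polynomial time. This gives total time $2^{O(\sqrt n)}$. ∎

## References

1. R. Chitnis. A tight lower bound for edge-disjoint paths on planar DAGs. *SIAM J. Discrete Math.*, 2023. arXiv:2101.10742.
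2. M. Cygan, D. Marx, M. Pilipczuk, M. Pilipczuk. The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable. *FOCS* 2013. arXiv:1304.4207.
3. T. Fluschnik, M. Hatzel, S. Härtlein, H. Molter, H. Seidler. The minimum shared edges problem on grid-like graphs. arXiv, March 2017.
4. T. Fluschnik, M. Sorge. The minimum shared edges problem on planar graphs. arXiv, 2016.
5. S. Fortune, J. Hopcroft, J. Wyllie. The directed subgraph homeomorphism problem. *Theoret. Comput. Sci.* 10 (1980), 111–121.
6. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. System Sci.* 63 (2001), 512–530.
7. D. E. Knuth, A. Raghunathan. The problem of compatible representatives. *SIAM J. Discrete Math.* 5 (1992), 422–427.
8. D. Lichtenstein. Planar formulae and their uses. *SIAM J. Comput.* 11 (1982), 329–343.
9. D. Müller. On the complexity of the planar directed edge-disjoint paths problem. *Math. Program.* 105 (2006), 275–288.
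10. G. Naves. The hardness of routing two pairs on one face. *Math. Program.* 131 (2012), 49–69. arXiv:0911.3024.
11. G. Naves, A. Sebő. Multiflow feasibility: an annotated tableau. In *Research Trends in Combinatorial Optimization*, Springer, 2009.
12. A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. *SIAM J. Comput.* 23 (1994), 780–788.
13. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.
14. R. Tamassia. On embedding a graph in the grid with the minimum number of bends. *SIAM J. Comput.* 16 (1987), 421–444.
15. J. Vygen. NP-completeness of some edge-disjoint paths problems. *Discrete Appl. Math.* 61 (1995), 83–90.
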